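\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
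\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tD}{\widetilde{\mathcal{D}}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ehk}{e_{\mathrm{HK}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\frk}{frk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\GL}{GL}

\title[Limit multiplicities of spherical varieties]{On the Limit Hilbert--Kunz Multiplicities and $F$-signatures of Determinantal and Spherical Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $R$ be the coordinate ring of a complex affine spherical variety, for instance a generic, symmetric or Pfaffian determinantal ring, or the Pl\"ucker ring of a Grassmannian. We prove that the Hilbert--Kunz multiplicities and the $F$-signatures of the reductions of $R$ modulo $p$ converge as $p\to\infty$, and that the limits are rational. The reason is that, up to a negligible summand, the Frobenius pushforward is built from finitely many modules defined in characteristic zero. Their densities are integrals, over rational polytopes, of polynomials obtained from the Weyl dimension formula.
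\end{abstract}

\section{Introduction}

Let $G$ be a connected complex reductive group, and let $R$ be the coordinate ring of an affine spherical $G$-variety of dimension $d>0$. Thus $R$ is normal, and a Borel subgroup has a dense orbit on $\Spec R$. Fix a maximal ideal $\fm$ and an $\fm$-primary ideal $I$, neither of which needs to be $G$-stable. These data are defined over a finitely generated ring $A\subset\CC$, and each homomorphism $A\to k=\overline{\mathbb F}_p$ gives reductions $R_k$, $\fm_k$, $I_k$. We ask whether the Hilbert--Kunz multiplicity $\ehk(I_k)$ and the $F$-signature $s(R_k,\fm_k)$ have limits as $p\to\infty$. The two theorems below give the answer.

\begin{theorem}[Proposition \ref{density} and Theorem \ref{limit}]\label{main}
There are finitely generated $R$-modules $M_1,\dots,M_t$, rational numbers $c_1,\dots,c_t\ge0$ and an integer $w\geq1$, all independent of $\fm$ and $I$, such that the following hold once $A$ is large enough.
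\begin{enumerate}
\item For every $A\to k$ there is a decomposition
$$(F_*R_k)^{\oplus w}\cong Q_k\oplus\bigoplus_i M_{i,k}^{\oplus n_i},\qquad n_i=wc_ip^d+O(p^{d-1}),$$
in which $Q_k$ is generated by $O(p^{d-1})$ elements.
\item $\ehk(I_k)=\sum_i c_i\,\ell(M_i/IM_i)+O(1/p)$.
\item $s(R_k,\fm_k)=\sum_i c_i\frk_\fm(M_i)+O(1/p)$.
\end{enumerate}
\end{theorem}

In particular both limits exist and are rational, and a single denominator works for all ideals of $R$. The modules are given by (\ref{modules}) and the numbers $c_i$ by the integrals (\ref{integral}).

\begin{theorem}[Corollary \ref{applications}]\label{main2}
The limit Hilbert--Kunz multiplicity and the limit $F$-signature exist and are rational at every closed point of every complex spherical variety. In particular, $\lim_p\ehk(R_p)$ and $\lim_p s(R_p)$ exist and are rational when $R_p$ is one of the following graded $\mathbb F_p$-algebras:
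\begin{enumerate}
\item the ring defined by the minors of any given size of a generic or generic symmetric matrix;
\item the ring defined by the Pfaffians of any given size of a generic skew-symmetric matrix;
\item the section ring of an ample line bundle on a Grassmannian, or on any flag variety $G/P$.
\end{enumerate}
\end{theorem}

We recall the two invariants. The limits in the definition exist by Monsky \cite{Mo} and Tucker \cite{Tu}.

\begin{defn}
Let $F^e_*R_k$ be $R_k$ viewed as a module through the $e$-th power of Frobenius. Let $\frk_\fm(M)$ be the largest rank of a free summand of $M_\fm$. Then
$$\ehk(I_k)=\lim_{e\to\infty}\frac{\ell(F^e_*R_k/I_kF^e_*R_k)}{p^{ed}},\qquad s(R_k,\fm_k)=\lim_{e\to\infty}\frac{\frk_{\fm_k}(F^e_*R_k)}{p^{ed}}.$$
\end{defn}

Both numbers usually depend on $p$. Whether they converge as $p\to\infty$, and so define invariants in characteristic zero, is a long-standing problem; see \cite{BLM,Sm,TY}. Convergence is known for toric rings, where there is no dependence on $p$ \cite{Wa,Si}, for Hilbert--Kunz multiplicities of two-dimensional graded rings \cite{Tr}, and for special hypersurfaces such as diagonal ones and simple singularities \cite{GM,CSTZ,CR}. For determinantal rings and Grassmannians, the closest results are the following two.

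\begin{theorem}[Huang--Meng--Pande--Tarasova {\cite[Theorem 3.1]{HMPT}}]
For $n\ge2$ and every $p$, the $F$-signature of the generic $n\times n$ determinantal hypersurface lies between $(n!)^2/(2n-1)!$ and $2/3$.
\end{theorem}

\begin{theorem}[Lyle {\cite[Theorem 1.2]{Ly}}]
For $n\ge 4$, the $F$-signature of the Pl\"ucker ring of $G(2,n)$ is a rational function of $p$ in the range $p\ge\max\{n-2,3\}$. Its limit has a closed expression in Bernoulli numbers.
\end{theorem}

Lyle also announces a sequel on matrices of rank two. His work rests on the decomposition of Frobenius pushforwards for $\mathrm{SL}_2$-invariants by Raedschelders, \v Spenko and Van den Bergh. To our knowledge, neither limit was known to exist for the $4\times4$ determinant or for $G(3,6)$. Theorem \ref{main}(1) is an asymptotic form of the \emph{$p$-uniformity} discussed in \cite{RSV}. It is observed there that $p$-uniformity for $\cO_{G/P}$ follows from the work of Bezrukavnikov and Mirkovi\'c \cite{BM}. Cai and Krylov \cite{CK} found evidence for it on wonderful compactifications of groups.

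Our starting point is the method by which Li \cite{Li} computed the generalized multiplicities of maximal minors and sub-maximal Pfaffians. One splits a module into pieces indexed by weights, measures each piece by the Weyl dimension formula, and turns the sum over a dilated polytope into an integral. In \cite{Li} the pieces are Schur modules. In characteristic $p$ the ring is no longer a direct sum of such modules, but $F_*R_k$ still splits into pieces indexed by weights modulo $p$. Our main task is to show that almost every piece consists of modules from a fixed finite list, with multiplicities given by the Weyl formula. For this we combine a $\cD$-module identity at the generic weight with \cite{BM} and with the inverse Cartier transform of Ogus and Vologodsky \cite{OV}. We do not obtain product formulas for the limits, nor the exact values at a fixed prime.

\medskip
\textbf{Organization.} Section 2 sets up the decomposition by weights modulo $p$. Section 3 proves the identity at the generic weight, and Section 4 uses it to identify the pieces. In Section 5 we sum over the weights and prove the main theorems. Section 6 lists some questions.

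\medskip
\textbf{Notations.} We write $\ell$ for length and $F$ for the absolute Frobenius. The ring $A$ is smooth over $\ZZ$. We enlarge it finitely many times, often without comment, so that the objects of finite type in the proof are defined and flat over $A$ and keep their properties on the fibers. In particular $p$ may be assumed large. Constants in $O(\cdot)$ do not depend on $A\to k$. Over $A$ and over $k$, differential operators are crystalline, that is, generated by functions and vector fields without divided powers.

\section{Preliminaries on spherical varieties}

A general reference is \cite{Ti}. After passing to a finite cover, $G$ is the product of a simply connected semisimple group and a torus. Fix a Borel subgroup $B=TN$, whose roots are the positive ones. The Weyl group $W$ acts on $\ft^*$ by the dot action, centered at $-\rho$. The irreducible representation $V_\lambda$ has dimension
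\begin{equation}\label{weyl}
\delta(\lambda)=\prod_{\alpha>0}\frac{\langle\lambda+\rho,\alpha^\vee\rangle}{\langle\rho,\alpha^\vee\rangle}.
\end{equation}
We have a multiplicity-free decomposition $R=\bigoplus_{\lambda\in\Gamma}V_\lambda$. Put $\Lambda=\ZZ\Gamma$, $r=\rank\Lambda$ and $\fa^*=\Lambda\otimes\CC\subset\ft^*$.

Let $X\to\Spec R$ be a projective equivariant resolution, so that $H^0(X,\cO_X)=R$. The group $B$ has finitely many orbits on $X$. Let $X^\circ$ be the open one; the $N$-orbits in it have codimension $r$. For $\lambda\in\Lambda$ let $f_\lambda$ be the rational $B$-eigenfunction of weight $\lambda$ with value $1$ at a fixed point of $X^\circ$. Then $f_\lambda f_\mu=f_{\lambda+\mu}$. The ideal in $R$ of the complement of the open orbit contains a highest weight vector. Hence $X^\circ=\{f_\nu\ne0\}$ for some nonzero $\nu\in\Gamma$.

Let $\cZ=\Gamma(X,\cD_X)^G$. An operator $z\in\cZ$ acts on $V_\lambda\subset R$ by a scalar $z(\lambda)$.

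\begin{theorem}[Knop \cite{Kn}]\label{knop}
The functions $\lambda\mapsto z(\lambda)$ identify $\cZ$ with $\CC[\fa^*]^{W_X}$. Here $W_X$ is a finite group of affine transformations of $\fa^*$, each induced by the dot action of an element of $W$.
\end{theorem}

The algebra $\cZ_k=k[\fa^*]^{W_X}$ acts on $R_k$. It commutes with multiplication by $p$-th powers, so it acts on $F_*R_k$ by module endomorphisms. For $\lambda\in\Lambda$, let $R_{k,\lambda}\subset F_*R_k$ be the generalized eigenspace of the character $z\mapsto z(\lambda)$.

\begin{lemma}\label{negligible}
We have $F_*R_k=\bigoplus R_{k,\lambda}$, where $\lambda$ runs over $(\Lambda/p\Lambda)/W_X$. For a fixed nonzero $z\in\cZ$, the sum of the $R_{k,\lambda}$ with $z(\lambda)=0$ in $k$ is generated by $O(p^{d-1})$ elements.
\end{lemma}

\begin{proof}
Choose a finite-dimensional $G$-stable subspace $V\ni1$ that generates $R$. The span $V^n$ of its $n$-fold products is $\bigoplus_{\lambda\in\Gamma_n}V_\lambda$, where $\Gamma_n$ lies in a ball of radius $O(n)$. By generic freeness of the associated graded ring, we may assume that $V_A^n$ and $R_A/V_A^n$ are free over $A$ for all $n$. Then $V^n_A=V^n\cap R_A$ is stable under $\cZ_A$. It is killed by the product of the kernels of the characters $\lambda\in\Gamma_n$, and this gives the decomposition.

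Let $m$ be the number of positive coroots that do not vanish on $\Lambda$. By (\ref{weyl}), $\delta(\lambda)=O(n^m)$ on $\Gamma_n$. Take independent $\gamma_1,\dots,\gamma_r\in\Gamma$. The weights $\sum a_i\gamma_i$ with $n\le a_i<2n$ lie in $\Gamma_{O(n)}$, and $\delta$ is at least a positive constant times $n^m$ on each of them. Since $\dim V^n=O(n^d)$, we get $m\le d-r$.

Now take $n=p\dim V$, so that $V_k^n$ generates $F_*R_k$. The summand in question is generated by the generalized kernel of $z$ on $V_k^n$. The characteristic polynomial of $z$ on $V^n_A$ is $\prod_{\lambda\in\Gamma_n}(x-z(\lambda))^{\delta(\lambda)}$. So this kernel has dimension $\sum\delta(\lambda)$, summed over the $\lambda\in\Gamma_n$ with $z(\lambda)=0$ in $k$. We may assume that $z$ is a nonzero polynomial over $k$. It then has $O(p^{r-1})$ zeros on $\Lambda/p\Lambda$, and each residue class meets $\Gamma_n$ in $O(1)$ points. The sum is therefore $O(p^{r-1}p^{d-r})$.
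\end{proof}

The lemma allows us to discard the weights on any fixed hypersurface. So it is enough to understand the generic weight, and this can be done in characteristic zero.

\section{Decompositions of \texorpdfstring{$\cD$}{D}-modules at the generic weight}

Let $\cB=G/B$. Let $\cA$ be the sheaf on $\cB$ of $T$-invariant vector fields on the torsor $G/N$, and let $\tD$ be its enveloping algebra. The sections of $\cO(\mu)$ are the functions with $f(gt)=\mu(t)f(g)$. The central subalgebra $S=\Sym\ft\subset\tD$ acts on $\cO(\mu)$ through $\mu$, and $H^0(\cO(\mu))=V_\mu^*$ for dominant $\mu$.

Let $U$ be the enveloping algebra of $\fg$ and put $Z=U^G$. The map $U\to\tD$ identifies $Z$ with $S^W$. We map $Z$ to $\cZ$ by the antipode followed by the action on $X$. The two resulting maps $Z\to\CC[\fa^*]$ then agree. In particular $\cZ$ is finite over $Z$.

Let $\fP\subset S$ be the ideal of $\fa^*$, and let $K=\CC(\fa^*)$. The point $0\in\fa^*$ is regular for the dot action, so $S$ is \'etale over $Z$ at $\fP$. Therefore $\cZ\otimes_ZS_\fP=\cZ\otimes_ZK$ is a finite product of fields. Multiplication $\cZ\otimes_ZK\to K$ is the projection to one factor; call its idempotent $\epsilon$. Choose $\eta\in\cZ\otimes S$ with image $b_1\epsilon$, for some $b_1\in S\setminus\fP$.

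Put $Y=X\times\cB=G\times^BX$ and $\cD=\cD_X\boxtimes\tD$. The diagonal action gives a map $\fg\to\cD$, whose image commutes with $\cZ\otimes S$. Hence $\cZ\otimes S$ acts on the Chevalley--Eilenberg complex $C^\bullet(\fg,\cK)$ of any left $\cD$-module $\cK$. We will compare this complex with a logarithmic one.

Choose a projective $B$-equivariant log resolution $X'\to X$ of $X\setminus X^\circ$ that is an isomorphism over $X^\circ$. Put $Y'=G\times^BX'$, with its maps
$$\sigma:Y'\to Y,\qquad \pi:Y'\to\cB.$$
The open $G$-orbit $j:\Omega\hookrightarrow Y$ is also the complement in $Y'$ of a simple normal crossings divisor $E=\sum E_l$. The pair $(Y',E)$ is locally a product over $\cB$. On the $T$-torsor $G\times^NX'$ over $Y'$ we have the $G$-invariant rational functions $\varphi_\lambda[g,x]=f_\lambda(x)$, for $\lambda\in\Lambda$. They are rational sections of $\pi^*\cO(\lambda)$. Choose rational cocharacters $v_l\in\ft$ with
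$$\operatorname{div}\varphi_\lambda=\sum_l\langle\lambda,v_l\rangle E_l\qquad(\lambda\in\Lambda).$$
Since $\langle\nu,v_l\rangle>0$, no $v_l$ vanishes on $\fa^*$.

Let $\cA'$ be the sheaf on $Y'$ of $T$-invariant vector fields on this torsor that are tangent to $E$, and set
$$\cF=\{\xi\in\cA' : \xi\varphi_\lambda=0\text{ for all }\lambda\in\Lambda\}.$$
This is the kernel of the map $\cA'\to\fa\otimes\cO$ given by the forms $\dd\log\varphi_\lambda$. That map is already onto on $\ft\otimes\cO$, so $\cF$ is a subbundle, and it is closed under brackets. The action of $G$ gives a map $\fg\otimes\cO\to\cF$. It is onto over $\Omega$, because the $N$-orbits in $X^\circ$ have codimension $r$.

For an $\cA'$-module $\cH$, write $C^\bullet(\cF,\cH)=\bigwedge^\bullet\cF^\vee\otimes\cH$ for its de Rham complex along $\cF$. Restrict cochains to $\fg$, use $R\sigma_*\cO_{Y'}=\cO_Y$, and invert $\eta$. This gives a natural morphism
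$$\Psi_\cK:\ R\sigma_*C^\bullet(\cF,L\sigma^*\cK)\longrightarrow C^\bullet(\fg,\cK)[\eta^{-1}].$$
All of these constructions make sense over $A$ and over $k$, and so does the next lemma.

\begin{lemma}\label{residue}
Let $\cK$ be a left $\cD$-module such that the local equations of $E$ are nonzerodivisors on $\sigma^*\cK$. Let $D=\sum n_lE_l$. If $n_l+v_l\in S$ acts invertibly on $\cK$ for a given $l$, then
$$C^\bullet(\cF,\sigma^*\cK(D-E_l))\longrightarrow C^\bullet(\cF,\sigma^*\cK(D))$$
is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Locally, trivialize the torsor and take coordinates adapted to $E$, with $E_l=\{y=0\}$. Then $\varphi_\lambda$ is the product of $\lambda(t)$, a Laurent monomial and a unit $u_\lambda$. Choose $\tau\in\ft\otimes\cO$ with $\langle\lambda,\tau\rangle=\partial_yu_\lambda/u_\lambda$ for all $\lambda\in\Lambda$. Then
$$\xi=y\partial_y-v_l-y\tau$$
lies in $\cF$. We have $[\xi,\cA']\subset y\cA'$, and hence $[\xi,\cF]\subset y\cF$. Since $\partial_y$ acts on $\sigma^*\cK$, the field $\xi$ acts on $\sigma^*\cK(D)|_{E_l}$ as $-(n_l+v_l)$. So the Lie derivative along $\xi$ is invertible on the quotient complex. It is also null-homotopic by Cartan's formula, so the quotient is acyclic.
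\end{proof}

\begin{prop}\label{generic}
Over $\CC$, the morphism $\Psi_\cK$ is an isomorphism for $\cK=\cD_\fP=\cD\otimes_SS_\fP$.
\end{prop}

\begin{proof}
Consider the complex of free left modules $\cN^\bullet=\cD\otimes\bigwedge^{-\bullet}\fg$, which represents $\cD\otimes^L_U\CC$. Put $\cN=\cD/\cD\fg$. Then $C^\bullet(\fg,\cK)=\mathcal Hom_\cD(\cN^\bullet,\cK)$, and $\cZ\otimes S$ acts on $\cN^\bullet$ by right multiplication.

\emph{Step 1: $\cN^\bullet_\fP$ resolves $\cN_\fP$, and $\epsilon\cN_\fP$ is indecomposable.}
Let $\kappa\in\ft^*(K)$ be the generic point of $\fa^*$. For $\alpha>0$, the element $\langle\kappa+\rho,\alpha^\vee\rangle$ is either nonconstant or a positive integer. So $\kappa$ is regular and dominant. By Beilinson--Bernstein \cite{BB}, localization is an exact equivalence from $U\otimes_ZK$-modules to quasi-coherent $\tD\otimes_SK$-modules, with inverse $\Gamma(\cB,-)$.

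Let $O\subset X$ be an affine open set. Make $\cD_X(O)$ a left $U$-module by the antipode and right multiplication. Over $O\times\cB$ we have $\cN^\bullet=\tD\otimes_U^L\cD_X(O)$. Both $\tD$ and $U\otimes_ZS$ are flat over $S$, and $S$ is flat over $Z$. Hence $\cN^\bullet_\fP$ is the derived localization of
$$\cD_X(O)\otimes_ZS_\fP=\cD_X(O)\otimes_ZK.$$
It therefore has cohomology only in degree zero, and $\cN_\fP$ is a module over the ring of twisted differential operators $\cD_K=\cD\otimes_SK$ on $Y_K$. Moreover
$$\Gamma(Y,\epsilon\cN_\fP)=\Gamma(X,\cD_X)\otimes_\cZ K,$$
with the diagonal $\fg$ acting by commutators. Since $K$ is flat over $\cZ$, the $\fg$-invariants are $\cZ\otimes_\cZ K=K$. An endomorphism of $\epsilon\cN_\fP$ is determined by the image of the generator, which is invariant. Thus $\End(\epsilon\cN_\fP)=K$.

\emph{Step 2: $\Psi_{\cD_\fP}$ is an isomorphism over $\Omega$.}
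On $\Omega$ we have $\cD\fg=\cD\cF$. Passing to associated graded modules shows that $\cD\otimes\bigwedge^{-\bullet}\cF$ resolves $\cN|_\Omega$, and that
$$\cN|_\Omega\cong\cO_\Omega\otimes\CC[\fa^*]\cdot\varphi_\kappa.$$
Here $\varphi_\kappa$ is the formal product $\prod\varphi_{\lambda_i}^{\kappa_i}$, where $\kappa=\sum\kappa_i\lambda_i$ for a basis $\lambda_1,\dots,\lambda_r\in\Lambda$ of $\fa^*$. For $z\in\cZ$ we have $z\varphi_\kappa=z(\kappa)\varphi_\kappa$, since this holds on the Zariski dense set $\Gamma$. So $\epsilon$ is the identity on $\cN_\fP|_\Omega$. By Step 1, the map $\cN_\fP^\bullet\to\cD_\fP\otimes\bigwedge^{-\bullet}\cF$ is a quasi-isomorphism on $\Omega$. Dualizing it proves the claim.

\emph{Step 3: the source and the target both equal $Rj_*$ of their restrictions to $\Omega$.}
For the source, note that $n+v_l\notin\fP$ for every integer $n$. Lemma \ref{residue} then lets us allow poles of arbitrary order along $E$.

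For the target, note first that $\epsilon\cN_\fP$ is holonomic, because $G$ has finitely many orbits on $Y$. Let $\mathcal V$ be its restriction to $\Omega=\{\varphi_\nu\ne0\}$, and take $\lambda_1=\nu$ above. The exponent $\kappa_1$ is transcendental over $\CC(\kappa_2,\dots,\kappa_r)$. Bernstein's functional equation \cite{Be}, applied to $\mathcal V$ and to its dual, therefore shows that $j_!\mathcal V\to j_*\mathcal V$ is an isomorphism. This map factors through $\epsilon\cN_\fP$, so $j_!\mathcal V$ is a direct summand of it. By Step 1, $\epsilon\cN_\fP=j_!\mathcal V$.

The ideal $\fP S_\fP$ is generated by a regular sequence. So the target of $\Psi_{\cD_\fP}$ is
$$R\mathcal Hom_{\cD_\fP}(j_!\mathcal V,\cD_\fP)\cong R\mathcal Hom_{\cD_K}(j_!\mathcal V,\cD_K)[-\operatorname{ht}\fP].$$
Holonomic duality exchanges $j_!$ and $j_*$, which proves Step 3. Steps 2 and 3 give the proposition.
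\end{proof}

\begin{corollary}\label{spread}
There is $b\in S_A\setminus\fP$ with the following properties.
\begin{enumerate}
\item $\Psi_\cK$ is an isomorphism for every bounded complex $\cK$ of quasi-coherent left $\cD_A[b^{-1}]$-modules.
\item $(\cZ_A\otimes_{Z_A}S_A)[b^{-1},\eta^{-1}]=A[\fa^*][b^{-1}]$.
\end{enumerate}
\end{corollary}

\begin{proof}
The ring $S_\fP$ is faithfully flat over the local ring of $S_A$ at $\fP\cap S_A$. So a coherent right $\cD_A$-module that vanishes after $\otimes_{S_A}S_\fP$ is killed by an element of $S_A\setminus\fP$.

Take $\cK=\cD_A$. The source of $\Psi_\cK$ has coherent cohomology as a complex of right $\cD_A$-modules, because it is filtered by shifts of $R\sigma_*(\bigwedge^i\cF^\vee)\otimes\cD_A$. The complex $C^\bullet(\fg,\cD_A)$ also has coherent cohomology. After we invert a suitable multiple $b$ of $b_1$, the element $\eta/b_1$ acts on this cohomology as an idempotent. The cohomology of the target, and hence of the cone, is then coherent over $\cD_A[b^{-1}]$. By Proposition \ref{generic}, the cone vanishes once $b$ is replaced by a further multiple.

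This proves (1) for $\cK=\cD_A[b^{-1}]$. Both sides of $\Psi$ commute with direct sums, and $R\sigma_*$ has finite cohomological dimension. The general case follows by taking free resolutions locally on $Y$. Finally, (2) compares two finitely presented $S_A$-algebras that agree at $\fP$, so it too holds for a suitable multiple of $b$.
\end{proof}

No flatness over $A$ is required of $\cK$ in (1). We may therefore apply it in characteristic $p$.

\section{Decompositions of Frobenius pushforwards of spherical varieties}

In this section we work over $k$ unless stated otherwise. Put $c=\dim\cB$ and $\widetilde\fg=\Spec_\cB\Sym\cA$, the Grothendieck--Springer space. The maps $f\mapsto f^p$ and $\xi\mapsto\xi^p-\xi^{[p]}$ send $\Sym\cA$ to the center of $\tD$. They make $\tD$ a locally free sheaf of algebras on $\widetilde\fg$. We need the following results on modular representations.

\begin{theorem}[See {\cite[Proposition 3.4.1, Theorem 5.1.1]{BMR}, \cite[\S\S1.5, 1.6, 1.8]{BM}}]\label{BMthm}
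Let $p$ be large.
\begin{enumerate}
\item $R\Gamma(\cB,\tD)=U\otimes_ZS$.
\item On the formal neighborhood of the zero section of $\widetilde\fg$, we have $\tD=\prod\mathcal End(\cM_\lambda)$. Here $\lambda$ runs over representatives of the characters of $T$ modulo $p$, and $\cM_\lambda$ is a vector bundle of rank $p^c$ on which $\ft$ has generalized eigenvalue $\lambda$. For each character $\lambda$, it is normalized so that $\cM_\lambda|_\cB$ is the $\tD$-module $F_*\cO(\lambda)$.
\item For each alcove $\mathfrak A$ of the arrangement $\{\alpha^\vee\in\ZZ\}$, there is a vector bundle $\cE$ on $\widetilde\fg$, defined over a finite localization of $\ZZ$, with two properties. It is a tilting generator. Whenever $(\lambda+\rho)/p\in\mathfrak A$, the restriction of $\cE_k$ to the formal neighborhood has the same indecomposable summands as $\cM_\lambda$, up to multiplicity.
\end{enumerate}
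\end{theorem}

Other conventions replace $\cE$ by its dual or twist it by a fixed line bundle, which does not affect the statement. The torus factor of $G$ only multiplies $\widetilde\fg$ by an affine space.

Let $\fB\subset\widetilde\fg$ be the subscheme defined by $\Sym^{>c}\cA$. From now on $\cM_\lambda$ denotes the restriction to $\fB$.

\begin{corollary}\label{weylmult}
For each alcove $\mathfrak A$ there are finitely many vector bundles $\cE_i$ on $\fB_A$, and integers $a_{i\mu}$, almost all zero, such that for $(\lambda+\rho)/p\in\mathfrak A$ we have
$$\cM_\lambda\cong\bigoplus_i\cE_{i,k}^{\oplus m_i(\lambda,p)},\qquad m_i(\lambda,p)=\sum_\mu a_{i\mu}\,\delta(\lambda+p\mu).$$
\end{corollary}

\begin{proof}
The algebra $H=\End(\cE)$ is finite over $\Sym\fg$ and commutes with base change. Its finite-dimensional quotient $\overline H=H/\fg^{c+1}H$ acts on $\cE|_\fB$. Over $\CC$, choose a primitive idempotent of $\overline H$ for each simple module, and let $\cE_i$ be its image. The radical of $\overline H$ and the matrix factors of its semisimple quotient spread out over $A$. So these idempotents remain primitive over $k$ and still account for all simple modules. Idempotents lift to the completion of $H_k$. Theorem \ref{BMthm}(3) thus gives a decomposition with some multiplicities $m_i$.

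As $\cE$ is a tilting generator, the simple $\overline H_\CC$-modules correspond to complexes supported on $\cB$. Their classes in $K_0(\cB)$ are dual to the classes of the $\cE_i|_\cB$ for the Euler form. Line bundles span $K_0(\cB)$, so there are integers $a_{i\mu}$ such that $\sum_\mu a_{i\mu}\chi(\cE_{i'}|_\cB\otimes\cO(\mu))$ is $1$ for $i=i'$ and $0$ otherwise. These Euler characteristics are the same over $k$. It remains to note that $\chi(F_*\cO(\lambda)\otimes\cO(\mu))=\delta(\lambda+p\mu)$.
\end{proof}

Next we recall the inverse Cartier transform of \cite{OV}, in the explicit form of \cite{LSZ}. We use it on $\cB$ with $\cL=\cA$, and on $(Y',E)$ with $\cL=\cA'$. Since $A$ is smooth, all our varieties lift to $W_2(k)$. Cover the base by affine open sets $O_i$. Over each of them choose a lift $F_i$ of the Frobenius of the $T$-torsor. We require that $F_i^*E_l=pE_l$, and that $F_i$ is equivariant for the lift on $T$ that raises characters to the $p$-th power. As in \cite{DI}, the lifts give $p$-linear maps $\zeta_i=F_i^*/p:\cL^\vee\to\cL^\vee$ and $h_{ii'}:\cL^\vee\to\cO$ with
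$$\dd\zeta_i=0,\qquad\zeta_{i'}-\zeta_i=\dd h_{ii'},\qquad h_{ii'}+h_{i'i''}=h_{ii''}.$$
Each $\zeta_i$ induces the inverse Cartier operator.

Let $\cG$ be a coherent $\Sym\cL$-module killed by $\Sym^{>c}\cL$. Let $\theta\in\mathcal End(\cG)\otimes\cL^\vee$ be minus the action. Define $C^{-1}\cG$ by gluing the connections $(F^*\cG,\nabla^{\rm can}+\zeta_i(\theta))$ along the maps $\exp h_{ii'}(\theta)$. This is an exact functor, and it does not depend on the lifts. The $p$-curvature of $C^{-1}\cG$ is the given action of $\cL$, and $\ft$ acts on it nilpotently.

\begin{lemma}\label{splitting}
For coherent sheaves $\cG$ on $\fB$ there is a natural isomorphism of $\tD$-modules $\cM_\lambda\otimes\cG\cong\cO(\lambda)\otimes C^{-1}\cG$.
\end{lemma}

\begin{proof}
By construction $C^{-1}\cG=C^{-1}(\cO_\fB)\otimes_{\cO_\fB}\cG$, so we may take $\cG=\cO_\fB$. The right side is then a module over $\mathcal End(\cM_\lambda)$ that is locally free of rank $p^c$ on $\fB$. Hence it is the tensor product of $\cM_\lambda$ and a line bundle. The normalization of $\cM_\lambda$ shows that this line bundle is trivial on $\cB$. It is then trivial on $\fB$, because $H^1(\cB,\Sym^n\cA)=0$ for $1\le n\le c$. This vanishing holds over $\CC$, where $H^1(\widetilde\fg,\cO)=0$, and hence for large $p$.
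\end{proof}

For a bounded complex $\cG$ of coherent sheaves on $\fB$, the sheaf $\cF$ acts $\cO$-linearly on $\pi^*\cG$ through $\cA'\to\pi^*\cA$. Put
$$\Kos(\cG)=\Big(\bigwedge\nolimits^\bullet\cF^\vee\otimes\pi^*\cG,\ \theta\wedge\Big).$$
This is a complex of coherent sheaves on $Y'$, and its definition makes sense over $A$. The next lemma is a variant for $\cF$ of the decomposition theorems of \cite{DI,OV,Sc}.

\begin{lemma}\label{cartier}
In the derived category of $\cO_{Y'}$-modules, $F_*C^\bullet(\cF,\pi^*C^{-1}\cG)\cong\Kos(\cG)$.
\end{lemma}

\begin{proof}
Locally on $\cB$, the torsor over $Y'$ is the product of $G/N$ and $X'$. Product lifts of Frobenius show that $\pi^*C^{-1}\cG=C^{-1}\pi^*\cG$.

We now change the lifts on $Y'$. We have $F_i^*\varphi_\lambda=\varphi_\lambda^p(1+pg_\lambda)$, where $g_\lambda\in\cO(O_i)$ is additive in $\lambda$. Choose $\tau\in\ft\otimes\cO(O_i)$ with $\langle\lambda,\tau\rangle=g_\lambda$, and translate $F_i$ by the point $1-p\tau$ of $T$. Then $F_i^*\varphi_\lambda=\varphi_\lambda^p$. Now $\zeta_i$ fixes the forms $\dd\log\varphi_\lambda$ and $h_{ii'}$ kills them. So both maps descend to $\cF^\vee$.

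For $i_0<\dots<i_q$, let $t_0,\dots,t_q$ be barycentric coordinates on the $q$-simplex. Put
$$h_t=\sum_a t_ah_{i_0i_a},\qquad\zeta_t=\zeta_{i_0}+\dd h_t,$$
where $\dd$ now also differentiates the $t_a$. Extend $\zeta_t$ multiplicatively to $\bigwedge^\bullet\cF^\vee$. In the chart $i_0$ define
$$\psi(\omega\otimes x)=\zeta_t(\omega)\otimes\exp(h_t(\theta))\,F^*x .$$
The form $\zeta_t(\omega)$ is closed, and $\zeta_{i_0}(\theta)+\dd h_t(\theta)=\zeta_t(\theta)$. So $\psi$ carries $\theta\wedge$ to the total covariant derivative. By the cocycle identity, $\psi$ is compatible with restriction to faces; on the face $t_0=0$ one uses the gluing map $\exp h_{i_0i_1}(\theta)$. Its total degree in the $t_a$ and $\dd t_a$ is at most $c+\rank\cF<p$. We can therefore integrate over simplices, and Stokes' formula holds. With the usual signs we get an $\cO$-linear chain map, natural in $\cG$, from $\Kos(\cG)$ to the \v Cech resolution of $F_*C^\bullet(\cF,C^{-1}\pi^*\cG)$.

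To see that it is a quasi-isomorphism, we may take $\cG$ to be a single sheaf. Filtering by powers of the ideal of $\cB$, we may also assume that $\theta=0$. On $O_i$ the map then becomes the tensor product of $\pi^*\cG$ with
$$\textstyle\bigwedge\zeta_i:\ \bigoplus_n\bigwedge^n\cF^\vee[-n]\longrightarrow F_*C^\bullet(\cF,\cO).$$
Choose a subtorus $T_1\subset T$ whose Lie algebra $\ft_1$ maps isomorphically to $\fa$. Then $\cF\cong\cA'/(\ft_1\otimes\cO)$. So locally $C^\bullet(\cF,\cO)$ is the tensor product of the logarithmic de Rham complex of $(Y',E)$ with $\bigwedge^\bullet(\ft/\ft_1)^*$. The displayed map is thus a quasi-isomorphism, by the logarithmic Cartier isomorphism. Both complexes are bounded and locally free, so it remains one after tensoring.
\end{proof}

We can now define the modules of Theorem \ref{main}. Consider the Koszul complex $\bigwedge^{-\bullet}\fg\otimes\Sym\cA$ of the map $\fg\otimes\cO\to\cA$. This map is onto, with kernel of rank $c$. So the terms $\bigwedge^a\fg\otimes\Sym^n\cA$ with $a+n>c$ form an acyclic subcomplex. Let $\cG_0$ be the quotient. It is a complex of coherent sheaves on $\fB$, defined over $A$.

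Fix a fundamental parallelepiped for $\Lambda$ in $\Lambda\otimes\mathbb R$. Cut it along the hyperplanes where some $v_l$, or some coroot that is nonzero on $\Lambda$, takes an integer value. We get finitely many open rational polytopes $\Delta$. On each of them the divisor
$$D_\Delta=\sum_l\lfloor\langle x,v_l\rangle\rfloor E_l\qquad(x\in\Delta)$$
is constant. So is the alcove $\mathfrak A_\Delta$ that contains $x+\varepsilon\rho$ for small $\varepsilon>0$. Let $\cE_{\Delta,i}$ and $m_{\Delta,i}$ be given by Corollary \ref{weylmult} for this alcove, and define over $A$
\begin{equation}\label{modules}
M_{\Delta,i}=\mathbb H^0\big(Y',\ \Kos(\cE_{\Delta,i}^\vee\otimes\cG_0)\otimes\cO(D_\Delta)\big).
\end{equation}
Since $Y'$ is proper over $\Spec R$, these are finitely generated modules. After enlarging $A$, their formation commutes with base change.

Finally we enlarge the polynomial $b$ of Corollary \ref{spread}. Multiply it by all the $v_l$. Multiply it also by $\alpha^\vee+n$, for every positive coroot that is nonzero on $\Lambda$ and every integer $0\le n\le\langle\rho,\alpha^\vee\rangle$. Then replace it by the product of its translates under elements of $W$ that represent $W_X$. Now $b|_{\fa^*}$ is a nonzero element of $\cZ$. Call $\lambda\in\Lambda$ \emph{good} if $b(\lambda)\ne0$ in $k$.

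If $\lambda$ is good, then $\lambda/p$ lies on none of the hyperplanes, and $\lambda\in p\Delta$ implies $(\lambda+\rho)/p\in\mathfrak A_\Delta$. Also $\lambda$ is regular modulo $p$, so it has trivial stabilizer in $W$ and in $W_X$.

\begin{theorem}\label{pieces}
If $\lambda\in\Lambda\cap p\Delta$ is good, then there is an isomorphism of $R_k$-modules
$$R_{k,\lambda}\cong\bigoplus_iM_{\Delta,i,k}^{\oplus m_{\Delta,i}(\lambda,p)}.$$
\end{theorem}

\begin{proof}
Put $\cG=\cM_\lambda^\vee\otimes\cG_0$ and $\cK_\lambda=\cM_\lambda\otimes\cG$. By Theorem \ref{BMthm}(2), $\cK_\lambda$ is the generalized $\lambda$-eigenspace of $S$ in $\tD\otimes_{\Sym\cA}\cG_0$. Since $b$ acts invertibly on it, Corollary \ref{spread} applies to $\cK=\cO_X\boxtimes\cK_\lambda$. The $p$-th powers of elements of $R_k$ are $\cD$-linear endomorphisms of $\cK$, so the isomorphism $\Psi_\cK$ commutes with them. We compute $\mathbb H^0(Y,-)$ of each side.

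\emph{The target.} Let $\mathfrak u$ be the restricted enveloping algebra. The algebra $U\otimes_ZS$ is free over the $p$-center of $U$. So Theorem \ref{BMthm}(1) and the definition of $\cG_0$ give $R\Gamma(\cK_\lambda)=(\mathfrak u\otimes_ZS)_\lambda$, where the subscript denotes the generalized eigenspace. Hence
$$\mathbb H^0(Y,C^\bullet(\fg,\cK))=\big((R_k\otimes\mathfrak u)^\fg\otimes_ZS\big)_\lambda.$$
Since $\mathfrak u$ is a Frobenius Hopf algebra, we have $(M\otimes\mathfrak u)^\fg\cong\Hom_{\mathfrak u}(\mathfrak u,M)=M$, naturally in the restricted module $M$. On invariants, the action of $Z$ on the second factor agrees with its action on the first through the antipode. The module above is therefore $(R_k\otimes_ZS)_\lambda$, compatibly with $\cZ_k$ and with $p$-th powers. By Corollary \ref{spread}(2), inverting $\eta$ gives $(R_k\otimes_{\cZ_k}k[\fa^*])_\lambda$. This is $R_{k,\lambda}$, because $\fa^*\to\fa^*/W_X$ is \'etale at $\lambda$.

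\emph{The source.} As $\pi$ is flat, $L\sigma^*\cK=\pi^*\cK_\lambda$. The section $\varphi_\lambda$ is killed by $\cF$. So Lemma \ref{splitting} gives an $\cF$-linear isomorphism
$$\pi^*\cK_\lambda\cong(\pi^*C^{-1}\cG)\Big(\sum_l\langle\lambda,v_l\rangle E_l\Big).$$
Each $v_l$ is nilpotent on $C^{-1}\cG$. By Lemma \ref{residue} we may lower each coefficient, one step at a time, until it is divisible by $p$. This replaces the divisor by $pD_\Delta$. The projection formula and Lemma \ref{cartier} now give
$$F_*C^\bullet(\cF,\pi^*\cK_\lambda)\cong\Kos(\cM_\lambda^\vee\otimes\cG_0)\otimes\cO(D_\Delta).$$
Take $\mathbb H^0$, and decompose $\cM_\lambda$ by Corollary \ref{weylmult}.
\end{proof}

\section{Multiplicities of spherical varieties}

Regard $m_{\Delta,i}$ as a polynomial with rational coefficients on $(\Lambda\otimes\QQ)\times\QQ$. Let $P_{\Delta,i}$ be its homogeneous component of degree $d-r$. Discard the pairs $(\Delta,i)$ for which $M_{\Delta,i}=0$. For the remaining pairs put
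\begin{equation}\label{integral}
c_{\Delta,i}=\frac1{|W_X|}\int_\Delta P_{\Delta,i}(x,1)\,\dd x,
\end{equation}
where $\Lambda$ has covolume one. This is a rational number, since both the polytope and the polynomial are rational. The precise form of our main result is as follows.

\begin{theorem}\label{limit}
For $A$ large enough we have
\begin{enumerate}
\item $\ehk(I_k)=\sum_{\Delta,i}c_{\Delta,i}\,\ell(M_{\Delta,i}/IM_{\Delta,i})+O(1/p)$;
\item $s(R_k,\fm_k)=\sum_{\Delta,i}c_{\Delta,i}\frk_\fm(M_{\Delta,i})+O(1/p)$.
\end{enumerate}
The lengths and free ranks on the right are computed over $\CC$.
\end{theorem}

We begin by summing over the weights, as in \cite{Li}.

\begin{prop}\label{density}
We have $c_{\Delta,i}\ge0$, and
$$(F_*R_k)^{\oplus|W_X|}\cong Q_k\oplus\bigoplus_{\Delta,i}M_{\Delta,i,k}^{\oplus n_{\Delta,i}},\qquad n_{\Delta,i}=|W_X|\,c_{\Delta,i}\,p^d+O(p^{d-1}),$$
where $Q_k$ is generated by $O(p^{d-1})$ elements.
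\end{prop}

\begin{proof}
The group $W_X$ acts freely on the good classes in $\Lambda/p\Lambda$. Each good class has exactly one representative in the union of the $p\Delta$. So Lemma \ref{negligible}, with $z=b|_{\fa^*}$, and Theorem \ref{pieces} give the decomposition with
$$n_{\Delta,i}=\sum_{\lambda\in\Lambda\cap p\Delta\ \text{good}}m_{\Delta,i}(\lambda,p).$$
We may assume that the polynomial $m_{\Delta,i}$ is nonzero. Let $P$ be its top homogeneous component, of degree $a$. Only $O(p^{r-1})$ points of $\Lambda\cap p\Delta$ fail to be good. Comparing the sum with an integral therefore gives
$$n_{\Delta,i}=p^{a+r}\int_\Delta P(x,1)\,\dd x+O(p^{a+r-1}).$$
The multiplicities are nonnegative, and the points $\lambda/p$ with $\lambda$ good become dense in $\Delta$. So $P(x,1)\ge0$ on $\Delta$, and the integral is positive. For large $p$, the module $M_{\Delta,i,k}$ is thus a nonzero summand of a torsion-free module. Comparing ranks gives $n_{\Delta,i}\le|W_X|p^d$, so $a\le d-r$. If $a=d-r$ then $P=P_{\Delta,i}$, and otherwise $P_{\Delta,i}=0$. In both cases the formula follows.
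\end{proof}

To pass from one Frobenius pushforward to all of them we need a uniform estimate. The argument is the known one of \cite{Tu,PT,Sm}. Estimates of this kind are also due to P\'erez, Tucker and Yao, as reported in \cite{Sm,HMPT}.

\begin{lemma}\label{uniform}
Let $\phi(M)$ be either $\ell(M/I_kM)$ or $\frk_{\fm_k}(M)$. Then
$$\lim_{e\to\infty}p^{-ed}\phi(F^e_*R_k)=p^{-d}\phi(F_*R_k)+O(1/p).$$
\end{lemma}

\begin{proof}
Both functions are additive on direct sums. If $M\to M'\to Q\to0$ is exact, then
\begin{equation}\label{subadd}
\phi(M')\le\phi(M)+\ell(R/I)\,\ell(Q/\fm_kQ).
\end{equation}
This is clear for the length. For the free rank, localize at $\fm_k$ and map $M'$ onto a free module of rank $a$. The image of $M$ in $k^a$ has codimension at most $\ell(Q/\fm_kQ)$, which gives the inequality.

Choose a Noether normalization $P=A[y_1,\dots,y_d]\subset R_A$ with $y_i\in\fm$, and suppose that $g$ elements generate $R_A$ over $P$. Let $\gamma\in P$ be the discriminant of a basis of the extension of fraction fields, chosen in $R_A$. We may assume that $R_k$ is a domain and that $\gamma\ne0$ in $P_k$. By \cite[Lemmas 6.4 and 6.5]{HH},
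$$\gamma R_k^{1/p}\subset P_k^{1/p}[R_k]\cong R_k^{\oplus p^d}.$$
So there are maps in both directions between $F_*R_k$ and $R_k^{\oplus p^d}$, whose cokernels $Q$ are killed by $\gamma$ and have at most $gp^d$ generators. With $q=p^e$,
$$\ell(F^e_*Q/\fm_kF^e_*Q)\le g^2p^d\,\ell\big(P_k/(\gamma,y_1^q,\dots,y_d^q)\big)\le g^2\deg(\gamma)\,p^dq^{d-1}.$$
Apply $F^e_*$ to the two maps and use (\ref{subadd}). This gives $\phi(F^{e+1}_*R_k)-p^d\phi(F^e_*R_k)=O(p^dq^{d-1})$, uniformly in $e$. Divide by $(pq)^d$ and sum over $e\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
Let $M$ be one of the modules $M_{\Delta,i}$. By generic freeness we may assume that $\ell(M_k/I_kM_k)=\ell(M/IM)$. The free rank is the rank of the evaluation pairing $\Hom_R(M,R)\times M\to R/\fm$. After enlarging $A$, the formation of $\Hom$ commutes with reduction and this rank is constant. So $\frk_{\fm_k}(M_k)=\frk_\fm(M)$.

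Now apply $\phi$ to Proposition \ref{density}. Since $\phi(Q_k)=O(p^{d-1})$, we get
$$p^{-d}\phi(F_*R_k)=\sum_{\Delta,i}c_{\Delta,i}\,\phi(M_{\Delta,i,k})+O(1/p).$$
Lemma \ref{uniform} finishes the proof.
\end{proof}

\begin{corollary}\label{applications}
Both limits exist and are rational at each closed point of a complex spherical variety, and for each family of rings in Theorem \ref{main2}.
\end{corollary}

\begin{proof}
By Sumihiro's theorem (see \cite{Ti}), the point has a $G$-stable open neighborhood that embeds equivariantly in a projective space. The normalization of the affine cone over its closure is an affine spherical $G\times\mathbb G_m$-variety. It contains a $\mathbb G_m$-bundle over the neighborhood as an open subset. Adjoining a variable to the ring and to the ideal changes neither invariant, so Theorem \ref{limit} applies.

The listed rings are defined over $\ZZ$. Over $\CC$ they are normal and multiplicity-free, hence spherical. The acting group is $\GL_m\times\GL_n$ for generic matrices, $\GL_n$ for symmetric and skew-symmetric ones, and $G\times\mathbb G_m$ for section rings. Every large prime is a residue characteristic of $A$, and extending $\mathbb F_p$ to $k$ changes neither invariant.
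\end{proof}

\begin{example}
Let $R$ be toric, with $G=T$. Then $\cB$ is a point, $W_X$ is trivial and the Koszul differential is zero. Each polytope carries one module, the rank one module $H^0(Y',\cO(D_\Delta))$, and its density is the volume of $\Delta$. Theorem \ref{limit} becomes a volume formula of the kind found in \cite{Wa,Si}.
\end{example}

\begin{example}
Let $R$ be the ring of $m\times n$ matrices of rank at most $r$. By the Cauchy formula, $\Gamma$ consists of the partitions with at most $r$ parts. The leading form of $\delta$ on $\Lambda=\ZZ^r$ is a constant times
$$\prod_{i=1}^r x_i^{m+n-2r}\prod_{i<j}(x_i-x_j)^2,$$
which has degree $d-r$. This is an integrand of Selberg type, like the one in \cite{Li}. The integrands in (\ref{integral}) are leading forms of integer combinations of the translates $\delta(\lambda+p\mu)$.
\end{example}

\section{Open questions}

The coefficients $a_{i\mu}$ come from the tilting bundles of \cite{BM}, and they become complicated as the rank grows. Nevertheless the limits have simple expressions for quadrics \cite{GM} and for $G(2,n)$ \cite{Ly}.

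\begin{question}
Is there a closed formula for the limit $F$-signature of the $n\times n$ determinant? Does this limit stay bounded away from zero as $n\to\infty$?
\end{question}

Our argument describes only the first Frobenius pushforward, and it discards the weights that are not good.

\begin{question}
Let $R$ be the coordinate ring of an affine spherical variety.
\begin{enumerate}
\item Can the list of modules in Theorem \ref{main}(1) be enlarged so that $Q_k=0$?
\item Is $s(R_k,\fm_k)$ rational for each large $p$?
\end{enumerate}
\end{question}

\end{document}
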